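# Singular inner functions are not $\ell^p$-multipliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell^p_A$ be the space of analytic functions on the unit disc with $p$-summable Taylor coefficients. Every inner function multiplies $\ell^2_A=H^2$ into itself. A question going back to Vinogradov asks whether a nonconstant *singular* inner function can multiply $\ell^p_A$ into itself for some $p\neq2$. We show that the answer is no, for every singular measure and every $p\ne2$. Such a function is not even a uniform limit of $L^p$ Fourier multipliers with exponents different from $2$. As a consequence, every nonconstant inner multiplier maps the disc onto the disc.

The proof starts from the comparison of random signs with spatial separation that Voigtlaender used to prove the rigidity of decomposition spaces. For a multiplier, this comparison shows that a bounded set of frequencies approximately describes the function on all intervals of a given length at once. We deduce that a multiplier cannot oscillate throughout a deep, uniformly branching tree of intervals. We then construct such trees from any singular inner multiplier.

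## 1. Introduction

The purpose of this paper is to decide whether singular inner functions can be $\ell^p$-multipliers. We first describe the problem and earlier work on it, then fix notation and state the results.

### 1.1. Motivation and related work

An analytic function $\varphi$ on the unit disc $\mathbb D$ is a **multiplier** of $\ell^p_A$ if $\varphi\cdot\ell^p_A\subset\ell^p_A$. For $p=2$ the multipliers are the bounded analytic functions, and for $p\in\{1,\infty\}$ they form the algebra $\ell^1_A$. For other exponents they are much harder to recognize; see [2, 3].

Vinogradov [14] found infinite Blaschke products that are multipliers for all $1<p<\infty$. Lebedev [10] extended his criterion to certain functions with uncountably many boundary singularities. In contrast, Verbitskiĭ [13] proved that the atomic function $\exp\frac{z+1}{z-1}$ is a multiplier only for $p=2$. The question whether *any* nonconstant singular inner function is a multiplier for some $p\ne2$ goes back to Vinogradov; see [8, 9] and the survey [2].

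The closest earlier results are due to Lebedev [8, 9], who excluded classes of singular inner functions through conditions on the closed support of the measure. In particular, the support must be a null set. This reflects the theorem of Lebedev and Olevskiĭ that $L^p$ Fourier multipliers with $p\neq2$ are essentially continuous almost everywhere [11]. To our knowledge, the general case has remained open. For comparison, some Besov-type spaces do have singular inner multipliers [4].

Our starting point comes from a different subject. In [15, Section 6], Voigtlaender tests embeddings between decomposition spaces on sums of $N$ frequency bumps. Random signs give such a sum the size $N^{1/2}$, whereas separating the summands in space gives it the size $N^{1/p}$. This "arbitrage" bounds $N$ and leads to a rigidity theorem for the underlying coverings. In Lemma 2.1 below, the multiplier itself separates the bumps, and the same comparison bounds the number of its local frequencies. The use of random signs for multipliers is classical; compare [6].

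### 1.2. Notation

We put $\widehat f(s)=\int f(x)e^{-2\pi ixs}\,dx$. For $1<p<\infty$, let $M_p$ be the space of all $m\in L^\infty(\mathbb R)$ satisfying $\|\widehat{mf}\|_p\le K\|\widehat f\|_p$ for $f\in L^2$, normed by the least such $K$. This algebra contains $C_c^\infty$. Its norm is invariant under complex conjugation and invertible affine changes of variable, and $M_p=M_{p'}\subset M_q$ for $p\le q\le2$. Hence
$$\mathcal M:=\text{the closure of }\bigcup_{1<p<2}M_p\text{ in }L^\infty(\mathbb R)$$
is a closed unital algebra, stable under conjugation.

A **scale** is an integer power of $2$. For a scale $\delta$, a **$\delta$-interval** is a dyadic interval $[a\delta,(a+1)\delta)$ with $a\in\mathbb Z$. Let $E_\delta$ denote averaging over the $\delta$-intervals, and put $\Delta_\delta=E_{\delta/2}-E_\delta$. The concentric dilate of an interval $I$ by the factor $a$ is $aI$. We set
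$$f_y(x)=\frac1y\int_0^yf(x+s)\,ds,\qquad [f]_\delta=\sup_{x\in\mathbb R}\Big(\frac1\delta\int_x^{x+\delta}|f|^2\Big)^{1/2}.$$
The norm $[\,\cdot\,]_\delta$ is translation invariant, so $[f_y]_\delta\le[f]_\delta$. The uncentered maximal function of a finite measure $\nu$ is written $\nu^*$. It satisfies $|\{\nu^*>s\}|\le2\|\nu\|/s$.

### 1.3. Overview of new results

**Theorem 1.1.** *Let $1\le p\le\infty$ with $p\neq2$. No nonconstant singular inner function is a multiplier of $\ell^p_A$.*

This follows from a local statement that also covers uniform limits of multipliers.

**Theorem 1.2.** *Let $\Theta$ be an inner function such that $x\mapsto\Theta(e^{ix})$ belongs to $\mathcal M$. Then the following hold:*

1. *The support of the singular measure of $\Theta$ lies in the closure of the zero set of $\Theta$.*
2. *If $\Theta$ does not extend analytically across $\zeta\in\partial\mathbb D$, then it takes every value $a\in\mathbb D$ in every neighborhood of $\zeta$.*
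3. *If $\Theta$ is nonconstant, then $\Theta(\mathbb D)=\mathbb D$.*

The obstruction behind these theorems does not involve analytic functions.

**Definition 1.3.** Let $\delta_0>\dots>\delta_n$ be scales, and let $0<\eta\le1$ and $b\ge1$. An **$(\eta,b)$-tree** of depth $n$ on these scales has a $\delta_0$-interval as its root. Each node of generation $j<n$ has at least $\max\{b,\eta\delta_j/\delta_{j+1}\}$ children, which are distinct $\delta_{j+1}$-intervals contained in it. A function $m$ **$\eta$-oscillates** on the tree if
$$\int_v|E_{\delta_{j+1}}m-E_{\delta_j}m|^2\ge\eta|v|\qquad\text{for every node $v$ of every generation }j<n.$$

**Theorem 1.4.** *For each real-valued $m\in\mathcal M$ and each $0<\eta\le1$, the $(\eta,16)$-trees on which $m$ $\eta$-oscillates have bounded depth.*

No bound on the ratios $\delta_j/\delta_{j+1}$ is assumed. This is essential, because a singular measure can look almost uniform over arbitrarily long ranges of scales.

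### 1.4. Structure of the paper

Section 2 contains the arbitrage argument and its consequences. Section 3 collects three auxiliary lemmas, and Section 4 proves Theorem 1.4. Section 5 extends that theorem to trees whose branches use different scales. Section 6 applies the extension to inner functions.

## 2. The local frequencies of a multiplier

In this section, $m\in\mathcal M$ satisfies $\|m\|_\infty\le1$, and $0<\varepsilon<1$. The point of the first lemma is that the set $\Xi$ does not depend on the position of the interval.

**Lemma 2.1.** *There is $R=R(m,\varepsilon)$ with the following property. For each scale $\delta$ there are a set $\Xi\subset\mathbb R$ with at most $R$ elements and a function $P$ with $[m-P]_\delta\le\varepsilon$ such that, on each $\delta$-interval $I$,*
$$P(x)=\sum_{\xi\in\Xi}c_{I,\xi}e^{i\xi x},\qquad|c_{I,\xi}|\le1.$$

*Proof.* We will choose $\Xi\subset(2\pi/\delta)\mathbb Z$ and let $P|_I$ be the corresponding part of the Fourier series of $m|_I$. Since this is an orthogonal projection, uniform approximation reduces the claim to $m\in M_p$ with $1<p<2$. The bound will depend only on $p$, $\varepsilon$ and $K=\|m\|_{M_p}$, so we may assume $\delta=1$.

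Put $g_I=\widehat{m1_I}$ and $h=|\widehat{1_{[0,1]}}|\in L^p$. The Plancherel–Pólya inequality gives
$$\sum_{n\in\mathbb Z}|g_I(n)|^p\le C_p\|g_I\|_p^p\le C_pK^p\|h\|_p^p .$$
For $0<\tau<1$, let $\Xi$ consist of the numbers $2\pi n$ such that $|g_I(n)|>\tau$ for *some* $1$-interval $I$. By Parseval's identity, $\int_I|m-P|^2\le C_pK^p\|h\|_p^p\,\tau^{2-p}$ for every $I$. Thus $[m-P]_1\le\varepsilon$ if $\tau$ is small.

It remains to bound the size of $\Xi$. Take distinct integers $n_1,\dots,n_N$ and $1$-intervals $I_1,\dots,I_N$, not necessarily distinct, with $|g_{I_k}(n_k)|>\tau$. Each $|g_I|$ is $\pi$-Lipschitz. Hence $|g_{I_k}|\ge\tau/2$ on the interval of length $\tau/\pi$ centered at $n_k$, and these intervals are disjoint. For independent random signs $\epsilon_k$, Jensen's inequality yields
$$N\frac\tau\pi\Big(\frac\tau2\Big)^p\le\int\max_k|g_{I_k}|^p\le\mathbb E\Big\|\sum_k\epsilon_kg_{I_k}\Big\|_p^p\le K^p\,\mathbb E\Big\|\sum_k\epsilon_k\widehat{1_{I_k}}\Big\|_p^p\le K^pN^{p/2}\|h\|_p^p .$$
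Since $p<2$, this bounds $N$. ∎

**Lemma 2.2.** *The following hold, with constants depending only on $m$, $\varepsilon$ and, in (3), on $D$.*

1. *There is $R$ such that for each scale $\delta$ some set $\Gamma$ of at most $R$ scales satisfies*
$$\sum_{\lambda\le\delta,\ \lambda\notin\Gamma}\int_I|\Delta_\lambda m|^2\le\varepsilon|I|\qquad\text{for all $\delta$-intervals }I.$$
2. *There is $\beta>0$ such that for each scale $\delta$ some measurable $B\subset[-\varepsilon\delta,\varepsilon\delta]$ satisfies $|B|\ge\beta\delta$ and $[m(\cdot+\sigma)-m]_\delta\le\varepsilon$ for all $\sigma\in B$.*
3. *For each $D\in\mathbb N$ there is $D'$ such that, for all scales $\delta_0>\dots>\delta_{D'}$, some $j$ with $1\le j\le D'-D$ satisfies*
$$[m_y(\cdot+s)-m_y]_{\delta_0}\le\varepsilon\qquad\text{whenever }|s|\le2\delta_j\text{ and }\delta_{j+D}\le y\le\delta_j.$$

*Proof.* Apply Lemma 2.1 with error $\varepsilon/4$, at the scale $\delta$ in (1) and (2), and at $\delta_0$ in (3). Write $R_0$ for the resulting bound, so that $|P|\le R_0$. Below, $a>0$ is small in terms of $R_0$ and $\varepsilon$.

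Ad (1): We have $|\Delta_\lambda e^{i\xi\cdot}|\le C\min\{|\xi|\lambda,(|\xi|\lambda)^{-1}\}$. Let $\Gamma$ consist of the scales $\lambda$ with $a\le|\xi|\lambda\le1/a$ for some $\xi\in\Xi$. Then $\sum_{\lambda\le\delta,\lambda\notin\Gamma}\|\Delta_\lambda P\|_\infty\le CR_0a$. The contribution of $m-P$ is controlled by the orthogonality of the $\Delta_\lambda$.

Ad (2): By the pigeonhole principle, there is $B_0\subset[0,a\delta]$ of measure at least $(a/C)^{R_0}a\delta$ on which each $e^{i\xi\cdot}$, $\xi\in\Xi$, varies by at most $a$. Put $B=B_0-\sigma_0$ for some $\sigma_0\in B_0$. For $\sigma\in B$ we have $|P(x+\sigma)-P(x)|\le R_0a$, unless $x$ is within $a\delta$ of $\delta\mathbb Z$. Therefore $[P(\cdot+\sigma)-P]_\delta\le CR_0\sqrt a\le\varepsilon/2$.

Ad (3): If $x$ is farther than $3\delta_j$ from $\delta_0\mathbb Z$, then
$$|P_y(x+s)-P_y(x)|\le4\sum_{\xi\in\Xi}\min\{|\xi|\delta_j,(|\xi|\delta_{j+D})^{-1}\}.$$
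For fixed $\xi$, the minimum exceeds $a$ for at most $D+1+2\log_2(1/a)$ values of $j$. If $D'$ is large, we can thus choose $j$ such that all the minima are at most $a$ and $\delta_j\le a\delta_0$. Then $[P_y(\cdot+s)-P_y]_{\delta_0}\le CR_0\sqrt a\le\varepsilon/2$. ∎

## 3. Trees, sumsets and test functionals

We need two combinatorial facts about trees and one way to bound multiplier norms from below.

**Lemma 3.1.** *In an $(\eta,b)$-tree of depth $n$, mark leaves of total length less than $(\eta/2)^n\delta_0$. Then there is an $(\eta/2,b/2)$-subtree with the same root and depth and with no marked leaves.*

*Proof.* Working upwards, mark a node if more than half of its children are marked. By induction, a marked node of generation $j$ contains marked leaves of total length at least $(\eta/2)^{n-j}\delta_j$. So the root is unmarked. Starting from it, keep the unmarked children of each retained node. ∎

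The next lemma adapts the known principle that sufficiently many thick Cantor sets add up to a set containing an interval; see [1].

**Lemma 3.2.** *For each $\eta$ there is an integer $\ell\ge2$ with the following property. For any $(\eta,4)$-tree on scales $\delta_0>\dots>\delta_n$ and any leaf $w_0$, there are at least $\delta_0/(5\ell\delta_n)$ tuples $(w_1,\dots,w_\ell)$ of leaves for which the sets*
$$\{a_1+\dots+a_\ell-(\ell-1)a_0:\ a_r\in w_r\text{ for }0\le r\le\ell\}$$
*are pairwise disjoint.*

*Proof.* **Step 1.** We find $\ell_1=\ell_1(\eta)$ such that any sum of $\ell_1$ sets, each of measure at least $\eta$ and each contained in a unit interval, contains a closed unit interval.

Let $f_r$ be the uniform probability densities on these sets. For $|s|\ge1/(8\pi)$ we have $|\widehat{f_r}(s)|\le1-c$ with $c=c(\eta)>0$. Indeed, on a unit interval, $e^{2\pi isx}$ lies in a given arc of length $a$ only on a set of measure $O(a)$.

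The convolution $F=f_1*\dots*f_{\ell_1}$ is continuous, and its maximum $F_{\max}$ is at least $1/\ell_1$. By Plancherel's theorem, the frequencies $|s|>1/(8\pi)$ contribute at most $(1-c)^{\ell_1-2}/\eta$ to $F$ in supremum norm. For large $\ell_1$ this is at most $F_{\max}/10$. By Bernstein's inequality, the remaining part of $F$ has derivative at most $1.1F_{\max}/4$ in modulus. Hence $F>0$ within distance $1/2$ of a maximum point, which proves the claim.

**Step 2.** Choose $\ell$ with $(\ell-\ell_1)\eta\ge8\ell_1$. For a leaf $w$, let $c(w)$ be its midpoint. For any other node $v$, let $c(v)$ be the mean of the smallest and largest values of $c$ on its children. Then $c(v)\in v$. If $v$ has generation $j$ and $N\ge4$ children, these two extreme values differ by at least $(N-2)\delta_{j+1}\ge\eta\delta_j/2$.

Suppose that $v_1,\dots,v_\ell$ have generation $j<n$ and that $|s-\sum_rc(v_r)|\le\ell_1\delta_j$. We claim that there are children $w_r$ of $v_r$ with $|s-\sum_rc(w_r)|\le\ell_1\delta_{j+1}$.

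By Step 1, the unions of the children of $v_1,\dots,v_{\ell_1}$ add up to a set containing a closed interval $H$ of length $\delta_j$. This interval lies within $\ell_1\delta_j$ of $\sum_{r\le\ell_1}c(v_r)$. For $r>\ell_1$, switch $w_r$ from the leftmost to the rightmost child, one index at a time. Then $\sum_{r>\ell_1}(c(w_r)-c(v_r))$ moves from at most $-2\ell_1\delta_j$ to at least $2\ell_1\delta_j$, in steps of at most $\delta_j$. At some stage, $s-\sum_{r>\ell_1}c(w_r)$ therefore lies in $H$, and so in some sum $w_1+\dots+w_{\ell_1}$ of children. This proves the claim.

**Step 3.** Iterate Step 2, starting with $\ell$ copies of the root. Every $s$ in a certain interval of length $\delta_0$ is then within $\ell\delta_n$ of $\sum_rc(w_r)$ for some leaves $w_1,\dots,w_\ell$. The corresponding set in the statement lies within $2\ell\delta_n$ of $s-(\ell-1)c(w_0)$. Now take values of $s$ spaced $5\ell\delta_n$ apart. ∎

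The last lemma is a quantitative form of a familiar phenomenon: for $p\ne2$, the points where a contractive multiplier equals $1$ are closed under affine integer combinations (compare [7]). We use de Leeuw's theorem in the following form [5, Theorem B.2.1]. If $F\in M_p$ is continuous, $x\in\mathbb R$ and $t\in\mathbb R^d$, then $n\mapsto F(x+n\cdot t)$ is a Fourier multiplier of $L^p(\mathbb T^d)$ of norm at most $\|F\|_{M_p}$.

**Lemma 3.3.** *Let $1<p<2$ and $\ell\ge2$. There are $\omega_0,\omega_1,\gamma>0$ with $\omega_0+\ell\omega_1=1+\gamma$ such that the operators*
$$G_tF(x)=\omega_0F(x)+\omega_1\sum_{r=1}^\ell F(x+t_r)-\gamma F(x+t_1+\dots+t_\ell),\qquad t\in\mathbb R^\ell,$$
*satisfy $\|G_{t^{(k)}}\cdots G_{t^{(1)}}F\|_\infty\le\|F\|_{M_p}$ for all $k$, all $t^{(1)},\dots,t^{(k)}$ and all continuous $F\in M_p$.*

*Proof.* On $\mathbb T^\ell$, consider
$$f=1+\epsilon(z_1+\dots+z_\ell)+\alpha z_1\cdots z_\ell,\qquad h=|f|^{p-2}f/\|f\|_p^p,$$
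with small $\epsilon>0$ and $\alpha\in\mathbb R$. Both functions have real Fourier coefficients, and
$$\sum_n\widehat f(n)\widehat h(n)=1=\|f\|_p\|h\|_{p'}.$$

For $\alpha=0$, expand $|f|^{p-2}f=f^{p/2}\bar f^{\,p/2-1}$ in powers of $\epsilon$. Its coefficients at $0$, at the unit vectors $e_r$ and at $\mathbf 1=(1,\dots,1)$ have the leading terms
$$1,\qquad\tfrac p2\epsilon,\qquad\tfrac p2\big(\tfrac p2-1\big)\cdots\big(\tfrac p2-\ell+1\big)\epsilon^\ell .$$
The last one is nonzero, since $p/2$ is not an integer. Fix a small $\epsilon$, and then a much smaller $\alpha$ whose sign is opposite to that of $\widehat h(\mathbf 1)$. The function $\omega=\widehat f\,\widehat h$ then takes values $\omega_0>0$ at $0$, $\omega_1>0$ at each $e_r$ and $-\gamma<0$ at $\mathbf 1$. It vanishes elsewhere and has sum $1$.

The estimate follows from de Leeuw's theorem on $\mathbb T^{k\ell}$, tested on the tensor powers $f^{\otimes k}$ and $h^{\otimes k}$. ∎

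## 4. Multipliers do not oscillate on deep trees

We now prove Theorem 1.4. The plan is to find larger and larger values of the functionals from Lemma 3.3. If one functional is large at $a_0,\dots,a_\ell$ and small at $a_1+\dots+a_\ell-(\ell-1)a_0$, the next one gains a fixed factor. Lemma 3.2 supplies many candidates for the last point, and Lemma 2.2(3) shows that the functional is rarely large.

*Proof of Theorem 1.4.* After approximating $m$, multiplying it by a constant and decreasing $\eta$, we may assume that $m\in M_p$ is real, with $1<p<2$ and $\|m\|_\infty\le1$. Call an $(\eta,16)$-tree **admissible** if $m$ $\eta$-oscillates on it. Take $\ell$ from Lemma 3.2 for the parameter $\eta/4$, and take $\gamma$ and $G_t$ from Lemma 3.3.

Put $d_k=1+k\ell$. For $t=(t_0,t^{(1)},\dots,t^{(k)})\in\mathbb R^{d_k}$, define
$$\Phi^y_k(x,t)=G_{t^{(k)}}\cdots G_{t^{(1)}}\big(m_y(\cdot+t_0)-m_y\big)(x).$$
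This is a fixed linear combination of the values $m_y(x+n\cdot t)$, where $n$ ranges over
$$\mathcal N_k=\{0,1\}\times\{0,e_1,\dots,e_\ell,\mathbf 1\}^k.$$
The absolute values of its coefficients add up to $2(1+2\gamma)^k$. Lemma 3.3 gives $|\Phi_k^y|\le2\|m\|_{M_p}$.

Set $\kappa_k=\frac12\sqrt\eta\,(1+\gamma/2)^k$. Since $\kappa_k\to\infty$, it suffices to prove the following for every $k$.

> $(\mathrm U_k)$ There are $N_k\in\mathbb N$ and $0<\beta_k\le1$ such that for all scales $\delta_0>\dots>\delta_{N_k}$ there is $y\in[\delta_{N_k},\delta_0]$ with the following property. If $I$ is the root of an admissible tree on these scales, then $\Phi_k^y>\kappa_k$ on a proportion at least $\beta_k$ of $I\times[-2\delta_0,2\delta_0]^{d_k}$.

Note that $y$ depends on the scales, but not on the tree.

**Step 1: Proof of $(\mathrm U_0)$.** Choose $N_0$ with $2^{2-N_0}\le\sqrt\eta/2$, and let $y=\delta_{N_0}$. Then $|E_{\delta_1}m_y-E_{\delta_1}m|\le2y/\delta_1\le\sqrt\eta/2$. So $m_y$ has variance at least $\eta/4$ on $I$, and the mean of $|m_y(x')-m_y(x)|^2$ over $I\times I$ is at least $\eta/2$. Since $|m_y|\le1$, symmetry shows that $m_y(x')-m_y(x)>\kappa_0$ on a proportion at least $\eta/32$ of $I\times I$. Thus we can take $\beta_0=\eta/128$.

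Now assume $(\mathrm U_k)$. In Steps 2 and 3 we find a single good configuration that avoids a prescribed small set:

> $(\mathrm W)$ There are $N\in\mathbb N$ and $\zeta>0$ such that for all scales $\delta_0>\dots>\delta_N$ there is $y\in[\delta_N,\delta_0]$ with the following property. Let $I$ be the root of an admissible tree on these scales, and let $Z\subset\mathbb R$ be measurable with $|Z|\le\zeta\delta_0$. Then there are $x\in I$ and $t\in[-\delta_0,\delta_0]^{d_{k+1}}$ with
> $$\Phi^y_{k+1}(x,t)>(1+\tfrac34\gamma)\kappa_k\quad\text{and}\quad x+n\cdot t\notin Z\ \text{ for all }n\in\mathcal N_{k+1}.\tag{4.1}$$

**Step 2: Choice of parameters and scales.** Let $c=1/(4\ell+2)$ and $\theta_i=(1+c)^i\beta_k/2$, and let $L$ be minimal with $\theta_L>1$. Start with $b_0=\beta_k/2$ and $D_0=N_k$. Given $b_i$ and $D_i$ with $i<L$, put $\alpha_i=\theta_ib_i/(20\ell)$ and choose $\varepsilon_i\in(0,1)$ with
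$$(2\ell+1)\big(4(1+2\gamma)^k\varepsilon_i/\kappa_k\big)^2<\alpha_i/2 .$$
Let $D_{i+1}$ be the number that Lemma 2.2(3) provides for $\varepsilon_i$ and $D_i$, and set
$$b_{i+1}=\tfrac12c\,\theta_ib_i(\eta/4)^{D_{i+1}}.$$
Finally, put $N=D_L$. Choose first $\zeta'>0$ and then $\zeta>0$ such that
$$2^{d_k}(2\ell+1+4d_k)\zeta'<\tfrac12\min_{i<L}\alpha_i,\qquad2\zeta/\zeta'<(\eta/2)^N.$$

Let scales $\delta_0>\dots>\delta_N$ be given. Put $j_L=0$ and apply Lemma 2.2(3) successively to $\delta_{j_{i+1}},\dots,\delta_{j_{i+1}+D_{i+1}}$, for $i=L-1,\dots,0$. This yields indices with
$$j_{i+1}<j_i,\qquad j_i+D_i\le j_{i+1}+D_{i+1}.$$
Let $y$ be given by $(\mathrm U_k)$ for the scales $\delta_{j_0},\dots,\delta_{j_0+N_k}$. Write $\mathbb P$ for the uniform probability on $Q=[-2\delta_{j_0},2\delta_{j_0}]^{d_k}$.

By construction, $[\Phi_k^y(\cdot,\tau)]_{\delta_{j_{i+1}}}\le(1+2\gamma)^k\varepsilon_i$ for all $\tau\in Q$ and $i<L$. For every $\delta_{j_{i+1}}$-interval $v$, Chebyshev's inequality therefore gives
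$$|\{z\in(2\ell+1)v:\Phi_k^y(z,\tau)>\kappa_k/4\}|<\alpha_i|v|/2.\tag{4.2}$$

Now fix an admissible tree and a set $Z$ as in $(\mathrm W)$. Mark the leaves contained in $\{1_Z^*>\zeta'\}$. Lemma 3.1 gives an $(\eta/2,8)$-subtree $\mathcal T$ in which every node contains a point with $1_Z^*\le\zeta'$. Let $Z_\tau=\bigcup_{n\in\mathcal N_k}(Z-n\cdot\tau)$. For all $\tau\in Q$ and all nodes $v$ of $\mathcal T$ of generation at most $j_0$, the choice of $\zeta'$ yields
$$|Z_\tau\cap(2\ell+1)v|<\tfrac12\min_{i<L}\alpha_i\cdot|v|.\tag{4.3}$$

**Step 3: Proof of $(\mathrm W)$.** Suppose that no $(x,t)$ satisfies (4.1). Put $A_\tau=\{x:\Phi_k^y(x,\tau)>\kappa_k\}$. For a node $v$ of $\mathcal T$ of generation $j_i$, let
$$T_i(v)=\{\tau\in Q:|A_\tau\cap v|\ge b_i|v|\}.$$
We show by induction on $i$ that $\mathbb P(T_i(v))\ge\theta_i$ for all such $v$. This is absurd for $i=L$. For $i=0$ it follows from $(\mathrm U_k)$, applied to the original tree below $v$.

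Assume the bound for $i$. Suppose that some $v$ of generation $j_{i+1}$ has $\mathbb P(T)<(1+c)\theta_i$, where $T=T_{i+1}(v)$. Let $w$ range over the nodes of $\mathcal T$ of generation $j_i$ inside $v$. If $\tau\notin T$, then the $w$ with $\tau\in T_i(w)$ have total length at most $(b_{i+1}/b_i)|v|$. Hence
$$\sum_w|w|\,\mathbb P(T_i(w)\setminus T)\le(b_{i+1}/b_i)|v|.$$
Mark those $w$ for which $\mathbb P(T_i(w)\setminus T)>c\theta_i$. Their total length is less than $(\eta/4)^{D_{i+1}}|v|$. By Lemma 3.1, there is an $(\eta/4,4)$-tree with root $v$ whose leaves are unmarked nodes of generation $j_i$.

Each of these leaves satisfies $\mathbb P(T\cap T_i(w))\ge(1-c)\theta_i$, and thus $\mathbb P(T\setminus T_i(w))\le2c\theta_i$. Any $\ell+1$ of them therefore satisfy
$$\mathbb P\big(T_i(w_0)\cap\dots\cap T_i(w_\ell)\big)\ge(1-c-2c\ell)\theta_i=\theta_i/2.$$
Fix a leaf $w_0$ and take the tuples from Lemma 3.2. By averaging, a single $\tau\in Q$ lies in this intersection for at least $\theta_i|v|/(10\ell\delta_{j_i})$ of the tuples.

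For each such tuple, (4.3) shows that every set $w_r\cap A_\tau\setminus Z_\tau$ has measure at least $b_i\delta_{j_i}/2$. Fix points $a_r$ in these sets for $r\neq1$, and let $a_1$ vary in its set. Then
$$z=a_1+\dots+a_\ell-(\ell-1)a_0$$
ranges over a subset of $(2\ell+1)v$ of measure at least $b_i\delta_{j_i}/2$. Different tuples give disjoint sets, so these points $z$ cover measure at least $\alpha_i|v|$ in total.

By (4.2) and (4.3), one of them satisfies $z\notin Z_\tau$ and $\Phi_k^y(z,\tau)\le\kappa_k/4$. Take $x=a_0$ and $t=(\tau,a_1-a_0,\dots,a_\ell-a_0)$. Since $j_0\ge1$, all coordinates of $t$ lie in $[-\delta_0,\delta_0]$. None of $a_0,\dots,a_\ell,z$ belongs to $Z_\tau$, and
$$\Phi^y_{k+1}(x,t)>(1+\gamma)\kappa_k-\gamma\kappa_k/4 .$$
Thus (4.1) holds, contrary to our assumption. This completes the induction on $i$ and proves $(\mathrm W)$.

**Step 4: From $(\mathrm W)$ to $(\mathrm U_{k+1})$.** We perturb the single configuration by almost periods. Let $N_{k+1}=N$ and $d=d_{k+1}$, take $y$ from $(\mathrm W)$, and let $I$ be the root of an admissible tree. For a small $\varepsilon>0$, take $B$ and $\beta$ from Lemma 2.2(2) at the scale $\delta_0$. Let $(\sigma,\sigma')$ be uniformly distributed in $B\times B^d$, and put
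$$H(x)=\sum_{n\in\mathcal N_{k+1}}\mathbb E\,|m_y(x+\sigma+n\cdot\sigma')-m_y(x)|.$$
Then $[H]_{\delta_0}\le2^d(d+1)\varepsilon$.

Let $Z$ consist of the points of $(2d+1)I$ where $H>\sqrt\varepsilon$, together with the points within $\varepsilon\delta_0$ of an endpoint of $I$. We have $|Z|\le C_d\varepsilon\delta_0$. Choose $\varepsilon$ such that
$$C_d\varepsilon\le\zeta\qquad\text{and}\qquad2(1+2\gamma)^{k+1}\sqrt\varepsilon\le\gamma\kappa_k/8 .$$
Then $(\mathrm W)$ provides $(x,t)$ satisfying (4.1), and
$$\mathbb E\,|\Phi^y_{k+1}(x+\sigma,t+\sigma')-\Phi^y_{k+1}(x,t)|\le\gamma\kappa_k/8 .$$
By Markov's inequality, $\Phi^y_{k+1}(x+\sigma,t+\sigma')>\kappa_{k+1}$ with probability at least $1/2$. These points lie in $I\times[-2\delta_0,2\delta_0]^d$ and form a set of measure at least $(\beta\delta_0)^{d+1}/2$. This proves $(\mathrm U_{k+1})$. ∎

## 5. Synchronizing the scales

The stopping-time construction in the next section gives each interval its own next scale. Lemma 2.2(1) limits how many different next scales can occur at once, and this lets us recover a tree in the sense of Definition 1.3.

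Given $m$ and a power of two $A\ge2$, define for a dyadic interval $I$
$$r_A(I)=\int_I|E_{|I|/A}m-E_{|I|}m|^2=\sum_{|I|/A<\lambda\le|I|}\int_I|\Delta_\lambda m|^2.$$

**Proposition 5.1.** *Let $m\in\mathcal M$ be real with $\|m\|_\infty\le1$, and let $0<\eta<1$. Let $\mathcal A$ be a family of dyadic intervals such that, for each $I\in\mathcal A$:*

1. *$r_A(I)\ge\eta|I|$;*
2. *$I$ contains at least two members of $\mathcal A$ of a common length $\lambda(I)<|I|$, with total length at least $\eta|I|$.*

*Then $\mathcal A$ is empty.*

*Proof.* Suppose not. For each $I$, fix intervals as in (2) and call them its children. Let $\mathbb P_I$ be the law of the chain $I=I_0\supset I_1\supset\cdots$ that moves to a uniformly chosen child at each step. A descendant $I'$ at depth $i$ satisfies
$$|I'|\ge\eta^i|I|\;\mathbb P_I(I_i=I').\tag{5.1}$$

**Step 1: Only boundedly many next scales occur.** For a scale $\delta$, set
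$$\Sigma(\delta)=\{\lambda(I):I\in\mathcal A,\ \lambda(I)<\delta\le|I|\}.$$
If $\lambda=\lambda(I)<\delta\le|I|$, then the children of $I$ cover a proportion at least $\eta$ of some $\delta$-interval $J$. Hence $\sum_{\lambda/A<\lambda'\le\lambda}\int_J|\Delta_{\lambda'}m|^2\ge\eta^2|J|$. Lemma 2.2(1), with $\varepsilon=\eta^2/2$, now shows that $\#\Sigma(\delta)\le R$ for some $R$ independent of $\delta$.

**Step 2: An extremal choice.** Let $W(Y,\delta)$ be the maximum of $\#(\Sigma(\delta')\cap(Y,\infty))$ over the scales $\delta'\in(Y,\delta]$, with $\max\emptyset=0$. Consider the following property of an integer $q\ge0$:

> For all $n\in\mathbb N$ and $\varepsilon>0$ there are $I\in\mathcal A$ and $Y>0$ with $W(Y,|I|)\le q$ and $\mathbb P_I(|I_n|\le Y)\le\varepsilon$.

It holds for $q=R$, by taking $Y$ small. It fails for $q=0$, because $W(Y,|I|)=0$ forces $\lambda(I)\le Y$. Let $q\ge1$ be the least integer for which it holds.

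Failure for $q-1$ gives $n_0$ and $\varepsilon_0>0$ such that $\mathbb P_I(|I_{n_0}|\le Y)>\varepsilon_0$ whenever $W(Y,|I|)\le q-1$. The latter condition passes to descendants of $I$. By the Markov property, there is thus $s\in\mathbb N$ such that, for all $I\in\mathcal A$ and $Y>0$,
$$W(Y,|I|)\le q-1\quad\Longrightarrow\quad\mathbb P_I(|I_s|\le Y)\ge7/8.\tag{5.2}$$

**Step 3: Common scales.** Let $n$ be arbitrarily large and $\varepsilon<(4s)^{-n}$. Choose $I_*$ and $Y$ from the property of $q$. Call a descendant $I$ of $I_*$ at depth $i\le n$ **safe** if $\mathbb P_I(|I_{n-i}|\le Y)\le(4s)^i\varepsilon$. Then $I_*$ is safe, and every safe interval is longer than $Y$. By Markov's inequality, at most a fraction $1/(4s)$ of the children of a safe interval at depth less than $n$ are unsafe.

Define $\delta_0=|I_*|$ and
$$\delta_{j+1}=\min\big(\{\delta_j/2\}\cup(\Sigma(\delta_j)\cap(Y,\infty))\big).$$
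We claim that
$$W(\delta_{j+1},\delta_j)\le q-1.\tag{5.3}$$
If $\delta_{j+1}=\delta_j/2$, the left-hand side is zero. Otherwise, $\delta_{j+1}$ belongs to $\Sigma(\delta')\cap(Y,\infty)$ for every scale $\delta'\in(\delta_{j+1},\delta_j]$. This set has at most $q$ elements, and $\delta_{j+1}$ itself is not counted in (5.3).

From now on, only indices $j\le n/s$ are used. Put $\mathcal A_0=\{I_*\}$. For $j\ge1$, let $\mathcal A_j$ consist of the safe descendants at depth at most $js$ that have length at most $\delta_j$ and a parent longer than $\delta_j$. These intervals are pairwise disjoint. Their lengths are either $\delta_j$ or lie in $\Sigma(\delta_j)\cap(Y,\infty)$, so they are at least $\delta_{j+1}$.

Let $I\in\mathcal A_j$. If $|I|=\delta_{j+1}$, then $I\in\mathcal A_{j+1}$. Otherwise, (5.2) and (5.3) show that the chain from $I$ reaches $\mathcal A_{j+1}$ within $s$ steps with probability at least $7/8-1/4>1/2$. Any single proper descendant is visited with probability at most $1/2$. With $\theta=\eta^s/4$ and (5.1), we conclude in both cases:

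- the members of $\mathcal A_{j+1}$ cover a proportion at least $2\theta$ of $I$;
- $I$ contains at least two members of $\mathcal A_{j+2}$.

**Step 4: The tree.** Let $\mathcal G_j$ be the family of $\delta_j$-intervals of which $\mathcal A_j$ covers a proportion at least $\theta$. Each $I\in\mathcal A_j$ is a union of $\delta_{j+1}$-intervals, and by Step 3 a proportion at least $\theta$ of them belongs to $\mathcal G_{j+1}$. Hence $\mathcal G_{j+1}$ covers a proportion at least $\theta^2$ of each $J\in\mathcal G_j$.

Fix an integer $h\ge\max\{9,1+\log_2A\}$, and let $J\in\mathcal G_j$. Then $\mathcal G_{j+h}$ covers a proportion at least $\theta^{2h}$ of $J$. Moreover, $J$ contains at least $16$ members of $\mathcal A_{j+h-1}$, and therefore at least $16$ members of $\mathcal G_{j+h}$. Finally, $\delta_{j+h}\le\delta_{j+1}/A$, so
$$\int_J|E_{\delta_{j+h}}m-E_{\delta_j}m|^2\ge\sum_{I\in\mathcal A_j,\ I\subset J}r_A(I)\ge\eta\theta|J|.$$
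Nested members of $\mathcal G_0,\mathcal G_h,\mathcal G_{2h},\dots$ thus form a $(\theta^{2h},16)$-tree on which $m$ $\theta^{2h}$-oscillates. Its depth tends to infinity with $n$, while $\theta$ and $h$ stay fixed. This contradicts Theorem 1.4. ∎

## 6. Applications to inner functions

### 6.1. Local estimates

Let $\mu$ be a finite positive singular measure on $\mathbb R$. For $z=x+iy$ with $y>0$, put
$$S(z)=\exp\Big(i\int\frac{d\mu(t)}{t-z}\Big),\qquad u(z)=-\log|S(z)|=\int\frac{y\,d\mu(t)}{|t-z|^2}.$$
In this subsection and the next, we assume that the boundary function of $S$ agrees almost everywhere on an open interval $U$ with some $\widetilde S\in\mathcal M$ satisfying $\|\widetilde S\|_\infty\le1$. We write $m=\operatorname{Re}\widetilde S$.

All dyadic intervals considered are contained in $U$. For such an interval $J$ with midpoint $x_J$, set $d(J)=\mu(J)/|J|$ and $z_J=x_J+i|J|$.

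The first part of the following lemma says that a light interval cannot have a very heavy neighbor. It rests on the curvature of the boundary phase, which is also the obstruction in the atomic case [13].

**Lemma 6.1.**

1. *There are $c_0,C_0>0$ such that $d(J)<c_0$ implies $\mu(aJ)\le C_0a^4|J|$ for all $a\ge1$.*
2. *There is $\kappa\in(0,1)$ such that $d(J)\ge c_0$ implies $\int_J|m-E_{|J|}m|^2\ge4\kappa|J|$.*
3. *There is $c_1\in(0,c_0]$ with the following property. For each $\Lambda>0$ there is a power of two $A\ge2$ such that $d(J)<c_1$ and $u(z_J)\le\Lambda$ imply $\int_J|m-E_{2|J|/A}m|^2\le\kappa|J|$.*

*Proof.* On the interior of $J$, let $\psi(x)=\int_{J^c}(t-x)^{-1}\,d\mu(t)$. Almost everywhere on $J$ we have $S=e^{i\psi}e^{iH}$, where $H(x)=\mathrm{p.v.}\int_J(t-x)^{-1}\,d\mu(t)$. Kolmogorov's inequality $|\{|H|>s\}|\le C\mu(J)/s$ gives
$$\int_J|S-e^{i\psi}|^2\le\int\min\{4,H^2\}\le C\mu(J).\tag{6.1}$$

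Ad (1): Apply Lemma 2.1 to $\widetilde S$ with $\varepsilon=1/2$. Since $|S|=1$ almost everywhere, $|\int_JS\bar P|\ge|J|/2$. Hence $|\int_JS(x)e^{-i\xi x}dx|\ge|J|/(2R)$ for some $\xi$. If $d(J)<c_0$ and $c_0$ is small, (6.1) yields
$$\Big|\int_Je^{i(\psi(x)-\xi x)}\,dx\Big|\ge\frac{|J|}{4R}.$$
On the other hand,
$$\psi'''(x)=6\int_{J^c}\frac{d\mu(t)}{(t-x)^4}\ge\frac{\mu(aJ\setminus J)}{(a|J|)^4}.$$
Van der Corput's lemma [12, Chapter VIII] bounds the oscillatory integral by $C(\inf\psi''')^{-1/3}$. Therefore $\mu(aJ\setminus J)\le CR^3a^4|J|$, which proves (1).

Ad (2): Let $a\in[-1,1]$ be the mean of $m$ on $J$, and put $F=S^2-2aS+1$. Then $|F|\le4$, and $|F|=2|m-a|$ almost everywhere on $J$. The roots of $w^2-2aw+1$ are unimodular and $u(z_J)\ge4c_0/5$, so $|F(z_J)|\ge(1-e^{-4c_0/5})^2$.

Now $\log|F(z_J)|$ is at most the Poisson integral of $\log|F|$, and the Poisson kernel at $z_J$ is comparable to $1/|J|$ on $J$. By Jensen's inequality, the mean of $|F|^2$ on $J$ is bounded below in terms of $c_0$.

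Ad (3): By (6.1), we can choose $c_1$ such that $d(J)<c_1$ implies $\int_J|m-\cos\psi|^2\le\kappa|J|/4$. At points of $J$ whose distance to both endpoints is at least $\epsilon|J|$, we have $0\le\psi'\le Cu(z_J)/(\epsilon^2|J|)$. Choosing first $\epsilon$ small and then $A$ large gives
$$\int_J|\cos\psi-E_{2|J|/A}\cos\psi|^2\le\kappa|J|/4.$$
The two estimates imply (3), because $1-E_{2|J|/A}$ is an orthogonal projection on $L^2(J)$. ∎

### 6.2. Intervals of intermediate density

The dyadic densities of $\mu$ tend to $0$ Lebesgue-almost everywhere and to $\infty$ $\mu$-almost everywhere. We show that the intervals whose density lies between two fixed constants reproduce themselves as in Proposition 5.1.

**Proposition 6.2.** *Under the assumptions of Section 6.1, $\mu(U)=0$.*

*Proof.* Suppose that $\mu(U)>0$.

**Step 1: Seeds and active intervals.** Call a dyadic interval $J$ a **seed** if $d(J)\ge c_0$ and one of its halves has density less than $c_0$. By Lemma 6.1(1), every seed satisfies $\mu(3J)\le C_1|J|$, where $C_1=7^4C_0$. Since $\mu$ is singular, each dyadic interval of density at least $c_0$ is covered, up to a null set, by the maximal seeds it contains. In particular, there is a seed $J_0\subset U$.

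Write $\mu_J^*$ for the maximal function of $\mu|_{3J}$. Splitting $\mu$ into its parts on and off $3J$, we find an absolute constant $C_*\ge3$ such that, for dyadic $L\subset J$ and $x\in L$,
$$u(z_L)\le5\frac{|L|}{|J|}u(z_J)+C_*\mu_J^*(x),\qquad\mu(3L)\le C_*|L|\,\mu_J^*(x).\tag{6.2}$$

We choose constants in the following order. Let $C_2=4C_*C_1/\kappa$, and let $B\in\mathbb N$ satisfy $2\kappa(B-1)\ge5$. Choose a scale $\rho$ with
$$\rho<\min\Big\{\frac1{100},\ \frac{c_1}{4c_0B},\ \frac{c_1}{2C_0B(2B+1)^4}\Big\}.$$
Then choose $\Lambda\ge\max\{40C_*C_2/\rho,\ u(z_{J_0})\}$, and take $A$ from Lemma 6.1(3). Call a dyadic interval $I$ **active** if
$$d(I)\ge c_1,\qquad\mu(3I)\le C_2|I|,\qquad u(z_I)\le\Lambda.\tag{6.3}$$
The seed $J_0$ is active.

**Step 2: Energy below a seed.** We show that each seed $J$ with $u(z_J)\le\Lambda/10$ satisfies
$$\sum_{L\subset J\text{ active}}r_A(L)\ge2\kappa|J|.\tag{6.4}$$

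Such a seed is active. Its maximal inactive dyadic subintervals, which we call stopping intervals, cover it up to a null set. If a stopping interval violates the second or third condition in (6.3), then by (6.2) it lies in $\{\mu_J^*>C_2/(2C_*)\}$. These intervals have total length at most $\kappa|J|$. Lemma 6.1(3) applies to all the other stopping intervals. Since $|m|\le1$, we obtain
$$\sum_{L\text{ stopping}}\int_L|m-E_{2|L|/A}m|^2\le2\kappa|J|.$$

By orthogonality, the rest of $\int_J|m-E_{|J|}m|^2$ consists of two kinds of terms:

- $\int_L|\Delta_{|L|}m|^2$, for the dyadic $L\subset J$ not contained in a stopping interval;
- $\int_L|E_{2|L|/A}m-E_{|L|}m|^2$, for the stopping intervals $L$.

The intervals of the first kind are active, and they include the parents of all stopping intervals. For each of them, $r_A(L)$ dominates its own term plus the terms of those halves that are stopping intervals. Together with Lemma 6.1(2), this gives (6.4).

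**Step 3: An active interval contains many small seeds.** Let $I$ be active. Among its dyadic subintervals of length at most $\rho|I|$ and density at least $c_0$, let $\mathcal H$ be the family of maximal ones. By singularity, they carry $\mu|_I$. We claim that their total length is at least $B\rho|I|$.

This is clear if at least $B$ of them have length $\rho|I|$. Otherwise, each member of that length lies in $(2B+1)L$ for some dyadic $L\subset I$ of the same length with $d(L)<c_0$. By Lemma 6.1(1), these members have total mass at most $BC_0(2B+1)^4\rho|I|\le c_1|I|/2$. The shorter members thus have total mass at least $c_1|I|/2$. By maximality their densities are below $2c_0$, so their total length is at least $c_1|I|/(4c_0)\ge B\rho|I|$. This proves the claim.

Consequently, $I$ contains disjoint seeds of length at most $\rho|I|$ and of total length at least $B\rho|I|$. By (6.2), those with $u(z_J)>\Lambda/10$ lie in $\{\mu_I^*>\Lambda/(20C_*)\}$, a set of measure at most $\rho|I|$. Applying (6.4) to the others, we get
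$$\sum_{\substack{L\subset I\text{ active}\\ |L|\le\rho|I|}}r_A(L)\ge2\kappa(B-1)\rho|I|\ge5\rho|I|.\tag{6.5}$$

**Step 4: Selecting one scale.** Apply Lemma 2.2(1) with $\delta=|I|$ and $\varepsilon=\rho/\log_2A$. It yields a set of at most $R'$ lengths such that the intervals of all other lengths contribute at most $\rho|I|$ to (6.5). Here $R'\ge1$ is independent of $I$. Put
$$\eta=\rho/R',\qquad\mathcal A=\{L\text{ active}:r_A(L)\ge\eta|L|\}.$$

At the retained lengths, the intervals outside $\mathcal A$ contribute at most $R'\eta|I|=\rho|I|$. Since $r_A(L)\le|L|$, the members of $\mathcal A$ that are the only ones of their length in $I$ contribute at most $\sum_{\lambda\le\rho|I|}\lambda=2\rho|I|$.

At least $\rho|I|$ of the sum (6.5) remains. Hence, at one of the retained lengths, $I$ contains at least two members of $\mathcal A$, and their total length is at least $\rho|I|/R'=\eta|I|$.

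This holds for every active $I$. Thus $\mathcal A$ is nonempty and satisfies the hypotheses of Proposition 5.1, a contradiction. ∎

### 6.3. Proofs of the main results

*Proof of Theorem 1.2.* Ad (1): Let $\sigma$ be the singular measure of $\Theta$, written in the angular variable. Suppose that $e^{ix_0}$ is not in the closure of the zero set. Choose a short open interval $V\ni x_0$ whose image on the circle also avoids that closure. We have
$$-\frac{e^{it}+e^{iz}}{e^{it}-e^{iz}}=i\cot\frac{t-z}2,$$
and $\cot(s/2)-2/s$ is analytic near $0$. Hence $\Theta(e^{ix})=S(x)h(x)$ almost everywhere on $V$, where $S$ is the function of Section 6.1 for $\mu=2\sigma|_V$, and $h$ is smooth and unimodular on $V$.

Choose $\chi\in C_c^\infty(V)$ with $0\le\chi\le1$ and $\chi=1$ on an open interval $U\ni x_0$. Then $\widetilde S(x)=\chi(x)\overline{h(x)}\,\Theta(e^{ix})$ belongs to $\mathcal M$ and agrees with $S$ on $U$. Proposition 6.2 gives $\sigma(U)=0$.

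Ad (2): For $a\in\mathbb D$, the function $\Theta_a=(\Theta-a)/(1-\bar a\Theta)$ is inner. Its boundary function belongs to $\mathcal M$, by the geometric series. If $\Theta$ omits $a$ near $\zeta$, then $\Theta_a$ has no zeros near $\zeta$, and by (1) it has no singular mass there either. So $\Theta_a$ extends analytically across $\zeta$, and hence so does $\Theta$.

Ad (3): If $\Theta$ omits $a\in\mathbb D$, then $\Theta_a$ has no zeros, and by (1) its singular measure vanishes. Thus $\Theta_a$ and $\Theta$ are constant. ∎

*Proof of Theorem 1.1.* Let $\Theta$ be an inner multiplier of $\ell^p_A$. By the closed graph theorem and shift invariance, convolution with its Taylor coefficients is bounded in the $\ell^p(\mathbb Z)$ norm on finitely supported sequences.

If $p\in\{1,\infty\}$, the coefficients are therefore absolutely summable, and the boundary function belongs to every $M_q$. If $1<p<\infty$, we let the convolution act on each coset of $\mathbb Z$ in $\mathbb R$ and obtain a bounded operator on $L^p(\mathbb R)$. After a linear change of variable, this says that $x\mapsto\Theta(e^{ix})$ belongs to $M_p=M_{p'}$.

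In either case the boundary function lies in $\mathcal M$. If $\Theta$ has no zeros, Theorem 1.2(3) shows that it is constant. ∎

## Concluding remarks

Theorem 1.2 shows that each nonconstant singular inner function has positive uniform distance from the union of all the multiplier algebras with $p\neq2$. The proof gives no useful lower bound for this distance. It also does not decide whether an inner multiplier can have a singular factor supported on accumulation points of its zeros.
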